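\documentclass[preprint,3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{frontmatter}
\title{Hopf Invariants and Singular Extensions of Maps with Critical Fractional Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how scale-invariant nonlocal energies control the topology of a map from $\Sp^m$, $m\ge 2$, into a closed manifold. We show that every critical fractional Sobolev energy, and every gap potential with a small enough gap, bounds the least conformal energy in the homotopy class linearly. As a consequence, the sharp estimate of the Hopf invariant holds in $W^{s,m/s}$ for all $0<s<1$; Schikorra and Van Schaftingen had proved it for $s\ge m/(m+1)$. We then show that a map with critical trace energy $E$ has a manifold-valued extension whose weak $L^{m+1}$ energy is at most $C(E+E^{m+1})$. This replaces an exponential bound, and we construct targets for which the exponent $m+1$ cannot be lowered.
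\end{abstract}
\end{frontmatter}

\section{Introduction}

Many problems for maps $f$ from $\Sp^m=\R^m\cup\{\infty\}$ into a closed manifold $N\subset\R^\nu$ lead to one of the conformally invariant, nonlocal energies
\begin{equation}\label{eq:energies}
E_s(f):=\iint_{\R^m\times\R^m}\frac{|f(x)-f(y)|^{m/s}}{|x-y|^{2m}}\,\rd x\rd y,
\qquad
G_\delta(f):=\iint_{\{|f(x)-f(y)|>\delta\}}\frac{\delta^m}{|x-y|^{2m}}\,\rd x\rd y .
\end{equation}
The first is the critical Gagliardo energy of order $0<s<1$. It governs fractional harmonic maps and, for $s=m/(m+1)$, the boundary values of conformally invariant problems in dimension $m+1$. The second, the \emph{gap potential}, is much weaker, as it only records which pairs of values lie far apart. Both control the degree of a map $\Sp^m\to\Sp^m$ \cite{BBM,BBN,Ng07,Ng17}. The Hopf invariant $H(f)$ of a map $\Sp^{4n-1}\to\Sp^{2n}$ is more difficult, because it is a linking number and not the integral of a local density. Rivi\`ere \cite{Ri} bounded it by a power of $\int|Df|^m$, where $m=4n-1$. Van Schaftingen \cite{VS} raised the problem of proving the same power law for the energies \eqref{eq:energies}. Schikorra and Van Schaftingen \cite{SVS} did so for $E_s$ with $s\ge m/(m+1)$. To our knowledge the problem has remained open for smaller $s$ and for all gap potentials.

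We solve this problem, which parallels a result of von Brecht and Blair \cite{vBB} about knots. They bound the average crossing number of a curve by its distortion and its critical $\dot H^{3/2}$ norm. Their point is that a complexity measured by a Gauss integral is controlled by difference quotients summed over all positions and scales, provided a non-degeneracy condition holds. For maps, the non-degeneracy condition is that local averages of $f$ stay near $N$, and the energies \eqref{eq:energies} count the positions and scales at which it fails. The main step is to enclose these failures in disjoint regions whose total size is \emph{linear} in their number.

The next section collects the facts about averages that we need. In the third section we construct the enclosing regions and prove that
\begin{equation}\label{eq:intro1}
\inf_{g\simeq f}\int_{\R^m}|Dg|^m\,\rd x\le C\,G_\delta(f)
\end{equation}
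for every target, with $C$ independent of the small gap $\delta$. A Fourier estimate for the linking integral then gives
\begin{equation}\label{eq:intro2}
|H(f)|\le C\,G_\delta(f)^{\frac{m+1}{m}}\qquad\text{and}\qquad |H(f)|\le C_s\,E_s(f)^{\frac{m+1}{m}}\quad(0<s<1),
\end{equation}
with the best possible exponent. The fourth section treats the extension problem that originates in the work of Petrache and Rivi\`ere on global gauges \cite{PR}. A map $u:\R^m\to N$ with $E:=E_{m/(m+1)}(u)<\infty$ need not extend to an $N$-valued map on the half-space with derivative in $L^{m+1}$, but it does extend with derivative in the weak space $L^{m+1,\infty}$. We construct an extension $U$ with
\begin{equation}\label{eq:intro3}
\|DU\|_{L^{m+1,\infty}}^{m+1}\le C\,(E+E^{m+1}),
\end{equation}
and we show that no smaller power of $E$ works for all targets. The best earlier bounds we know for general targets are doubly exponential in $E$, due to Petrache and Van Schaftingen \cite{PVS}, and exponential, due to Bulanyi and Van Schaftingen \cite{BVS}.

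Our arguments owe a good deal to this literature. Locating the topology of a map where its averages degenerate goes back to Bourgain, Brezis and Mironescu \cite{BBM}, and the use of gap potentials to Bourgain, Brezis and Nguyen \cite{BBN}. The treatment of large and of small gaps is due to Nguyen \cite{Ng07,Ng17}. The papers \cite{PVS,VS} cover the degenerate set by hyperbolic balls and merge balls until they are disjoint. This gives finiteness theorems, but at an exponential cost, since the area of a hyperbolic sphere is exponential in its radius. The commutator methods of \cite{SVS,PS} avoid this loss but restrict $s$. We merge regions that resemble hyperbolic convex hulls, whose volume is known to grow linearly in the number of points \cite{BE}. The new ingredients are this merging estimate, the dilation of the resulting regions by monotone maps, and the example that proves optimality.

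\section{Preliminary Material}

Throughout, $m\ge2$ and $N\subset\R^\nu$ is a closed, connected, smooth submanifold. We identify continuous maps on $\Sp^m$ with continuous maps on $\R^m$ that have a limit at infinity. We write $B(x,r)$ for an open Euclidean ball, $\fint$ for a mean value and $\simeq$ for free homotopy. The half-space $\HH:=\R^m\times(0,\infty)$ has coordinates $(x,h)$. Its hyperbolic metric is the Euclidean length element divided by $h$, with volume $h^{-m-1}\rd x\rd h$. Derivatives are always measured in the Euclidean metric. The \emph{least conformal energy} of a continuous map $f:\Sp^m\to N$ is
$$
\cE(f):=\inf\left\{\int_{\R^m}|Dg|^m\,\rd x:\ g\simeq f,\ g\text{ Lipschitz on }\Sp^m\right\}.
$$

Fix a smooth retraction $\Pi:\mathcal U\to N$ defined on an open neighborhood of $N$. Call $\delta_0>0$ \emph{admissible} if $\mathcal U$ contains the set $\cK$ of all convex combinations of points of $N$ with mutual distances at most $\delta_0$. All small $\delta_0$ are admissible. For $N=\Sp^k$ and $\Pi(y)=y/|y|$, every
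\begin{equation}\label{eq:jung}
\delta_0<\sqrt{2+2/(k+1)}
\end{equation}
is admissible. Indeed, if $0\in\cK$ then Carath\'eodory's theorem gives $0=\sum\lambda_ia_i$ with $k+2$ terms, and so $2=\sum_{i,j}\lambda_i\lambda_j|a_i-a_j|^2\le\delta_0^2(1-\frac1{k+2})$.

We fix an admissible $\delta_0$. The set $\cK$ is compact, so we may also fix $\eta>0$ such that its closed $2\eta$-neighborhood lies in $\mathcal U$. The letters $c,C$ denote positive constants that depend only on $m,N,\Pi,\delta_0$ and the choices fixed in this section.

Choose a smooth $\varphi\ge0$ supported in $B(0,1)$ with integral one. For measurable $f:\R^m\to N$ put
$$
V(x,h):=\int\varphi(z)f(x+hz)\,\rd z,\qquad
\mathrm{osc}(x,h):=\fint_{B(x,h)}\fint_{B(x,h)}|f(y)-f(z)|\,\rd y\rd z .
$$
The map $V$ is smooth on $\HH$. Since the derivatives of the kernel have mean zero, we have
\begin{equation}\label{eq:osc}
h\,|DV(x,h)|+\dist(V(x,h),N)\le C\,\mathrm{osc}(x,h)\le C .
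\end{equation}
In particular $V$ is Lipschitz for the hyperbolic metric. The \emph{degenerate sets} of $f$ are
$$
\cB_\lambda:=\{(x,h)\in\HH:\dist(V(x,h),\cK)\ge\lambda\}.
$$
On $\HH\setminus\cB_{2\eta}$ the map $W:=\Pi\circ V$ is smooth, takes values in $N$ and obeys
\begin{equation}\label{eq:W}
|DW|\le C|DV|\le C/h .
\end{equation}

We shall use the following Poincar\'e inequality, which is the case $p=1$ of \cite[Theorem 1]{Ng11} applied to each component.
\begin{lemma}\label{lem:nguyen}
Let $\delta>0$, $B=B(x,h)$ and $\Gamma_\delta:=\{(y,z):|f(y)-f(z)|>\delta\}$. Then
$$
\mathrm{osc}(x,h)\le Ch^{1-m}\iint_{\Gamma_\delta\cap(B\times B)}\frac{\delta}{|y-z|^{m+1}}\,\rd y\rd z+C\delta .
$$
\end{lemma}
\noindent The next two lemmas are essentially known; see \cite{Ng07,Ng17,VS} for the first and \cite{Ng06} for part (a) of the second. We include proofs in the form we need.

\begin{lemma}\label{lem:volume}
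For $0<\delta\le\delta_0$, the hyperbolic volume of $\cB_\eta$ is at most $C\,G_\delta(f)$.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

\begin{lemma}\label{lem:standard}
\begin{enumerate}[\rm (a)]
\item Every Lipschitz $g:\Sp^m\to N$ satisfies $G_\delta(g)\le C\int|Dg|^m$ for all $\delta>0$.
\item Given $\alpha\in\pi_m(N,y_0)$ and $\epsilon>0$, some smooth representative $g$ of $\alpha$ equals $y_0$ outside a ball and satisfies $\int|Dg|^m\le\cE(\alpha)+\epsilon$. Consequently $\cE(\alpha\pm\beta)\le\cE(\alpha)+\cE(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof} See the appendix. \end{proof}

\section{Basic Energetics}

This section proves \eqref{eq:intro1} and \eqref{eq:intro2}. We first describe the regions that will enclose the degenerate set. Take a finite, non-empty set $S\subset\HH$, a center $a\in\R^m$ and a height $t>0$ such that
\begin{equation}\label{eq:data}
|z-a|\le t\quad\text{and}\quad 4r\le t\qquad\text{for all }(z,r)\in S.
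\end{equation}
Define the $1$-Lipschitz functions
$$
\sigma(x):=\min_{(z,r)\in S}\,(r+|x-z|),\qquad \rho(x):=\min\{\sigma(x),t\}.
$$
The \emph{block} with data $(S,a,t)$, and its \emph{weight}, are
$$
D:=\{(x,h):|x-a|\le2t,\ \rho(x)\le h\le2t\},\qquad w(D):=\int_{B(a,2t)}\sigma^{-m}\,\rd x .
$$
Thus a block is a cylinder from which finitely many cones hang down. It is a compact topological ball in $\HH$ with bicollared boundary. From \eqref{eq:data} we have
\begin{equation}\label{eq:sigma}
\rho\le\sigma\le4\rho\ \text{ on }\overline B(a,2t),\qquad \sigma(x)\ge\tfrac12|x-a|\ \text{ and }\ \rho(x)=t\ \text{ off }B(a,2t).
\end{equation}
In particular $w(D)\ge c$. The following lemma is the source of all our linear bounds.

\begin{lemma}\label{lem:merge}
Suppose that blocks $D_1,D_2$ with data $(S_i,a_i,t_i)$ intersect, and that $t_1\le t_2$. Then $(S_1\cup S_2,a_2,5t_2)$ are the data of a block $D$, and
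$$
w(D)\le w(D_1)+w(D_2)+C .
$$
\end{lemma}
\begin{proof}
Let $(y,h)\in D_1\cap D_2$. Each $(z,r)\in S_1$ has $|z-y|\le3t_1$, and so $|z-a_2|\le5t_2$. This verifies \eqref{eq:data}. By \eqref{eq:sigma} we also have $\sigma_2(y)\le4h\le8t_1$. Hence $\sigma_2(x)\le11t_1+|x-z|$ for every $(z,r)\in S_1$, which gives
$$
\sigma_2\le\sigma_1+11t_1\quad\text{on }\R^m .
$$
The new block has $\sigma=\min\{\sigma_1,\sigma_2\}$. On $B(a_1,2t_1)$ we use $\sigma^{-m}\le\sigma_1^{-m}+\sigma_2^{-m}$. Outside this ball, the mean value theorem and \eqref{eq:sigma} give
$$
\sigma^{-m}\le\sigma_2^{-m}+11m\,t_1\sigma_1^{-m-1}\le\sigma_2^{-m}+Ct_1|x-a_1|^{-m-1}.
$$
The integral of the last term over $\{|x-a_1|\ge2t_1\}$ is a constant. Finally $\sigma_2\ge t_2$ off $B(a_2,2t_2)$, so the integral of $\sigma_2^{-m}$ over $B(a_2,10t_2)$ is at most $w(D_2)+C$.
\end{proof}
\noindent Note that the cost of merging does not depend on the ratio $t_2/t_1$.

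\begin{proposition}\label{prop:blocks}
Let $f:\R^m\to N$ be measurable, with $G_\delta(f)<\infty$ for some $0<\delta\le\delta_0$. There is a finite, possibly empty, family of disjoint blocks $D_i$ whose interiors cover $\cB_{2\eta}$ and for which
$$
\sum_iw(D_i)\le C\,G_\delta(f).
$$
\end{proposition}
\begin{proof}
For $(z,r)\in\HH$ put $O(z,r):=\{(x,h):r+|x-z|<h<4r\}$. Choose a constant $\theta>0$ so small that $O(z,r)$ contains the hyperbolic $\theta$-ball about $(z,2r)$. By \eqref{eq:osc} we may also arrange that the hyperbolic $\theta$-neighborhood of $\cB_{2\eta}$ lies in $\cB_\eta$. Take a maximal $\theta$-separated family of points $(z_j,2r_j)$ in $\cB_{2\eta}$. The $\theta/2$-balls about them are disjoint, so by lemma \ref{lem:volume} their number $k$ is at most $CG_\delta(f)$. By maximality the sets $O(z_j,r_j)$ cover $\cB_{2\eta}$.

Start from the $k$ blocks with data $(\{(z_j,r_j)\},z_j,4r_j)$. They all have the same weight, by scaling. As long as two blocks intersect, replace them with the block from lemma \ref{lem:merge}. After fewer than $k$ steps the blocks are disjoint, and their total weight is at most $Ck$. Each $(z_j,r_j)$ belongs to the data of a final block, and \eqref{eq:data} shows that the interior of that block contains $O(z_j,r_j)$.
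\end{proof}

Now let $f:\Sp^m\to N$ be continuous with $G_\delta(f)<\infty$, and take these blocks. The space $\overline\HH\cup\{\infty\}$ is a closed $(m+1)$-ball. The map $V$ extends continuously to it, with boundary values $f$. Let $Y$ denote this ball with the interiors of the blocks removed, so that $W:Y\to N$ is continuous.

Since $m\ge2$ and gluing back the blocks gives a ball, the van Kampen and Mayer--Vietoris theorems show that $Y$ is $(m-1)$-connected. The outer sphere of $Y$ is homologous to the sum of the spheres $\partial D_i$. By the Hurewicz theorem the same relation holds in $\pi_m(Y)$, once the spheres are joined to a base point. Applying $W$ and lemma \ref{lem:standard}(b) gives
$$
\cE(f)\le\sum_i\cE(W|_{\partial D_i}).
$$

To estimate one term, parametrize $\partial D$ by a homeomorphism $\Theta:\Sp^m\to\partial D$ as follows. On $B:=B(a,2t)$ set $\Theta(x):=(x,\rho(x))$. On the complement of $B$, first invert in $\partial B$. Then apply a Lipschitz homeomorphism of $\overline B$ onto the side and lid of the cylinder $\overline B\times[t,2t]$, which sends $x\in\partial B$ to $(x,t)$ and is fixed up to translation and scaling. By \eqref{eq:W}, \eqref{eq:sigma} and conformal invariance,
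$$
\int_{\R^m}|D(W\circ\Theta)|^m\,\rd x\le C\int_B\rho^{-m}\,\rd x+C\le C\,w(D).
$$
Proposition \ref{prop:blocks} therefore yields $\cE(f)\le CG_\delta(f)$.

Lemma \ref{lem:standard}(a) provides the converse bound after minimizing over the homotopy class. To pass to $E_s$, put $p=m/s$ and use the layer-cake formula
\begin{equation}\label{eq:layer}
E_s(g)=p\int_0^{\diam N}\delta^{p-m-1}\,G_\delta(g)\,\rd\delta,\qquad \frac{p}{p-m}=\frac1{1-s}.
\end{equation}
We have proved the following.

\begin{theorem}\label{thm:main}
Let $m\ge2$ and let $f:\Sp^m\to N$ be continuous. For all $0<\delta\le\delta_0$,
$$
c\,\cE(f)\le\inf_{g\simeq f}G_\delta(g)\le C\,\cE(f).
$$
For all $0<s<1$, with $p=m/s$,
$$
c\,\delta_0^{\,p-m}\,\cE(f)\le(1-s)\inf_{g\simeq f}E_s(g)\le C(\diam N)^{p-m}\,\cE(f).
$$
The constants do not depend on $f$, $\delta$ or $s$.
\end{theorem}
\noindent Any bound for a homotopy invariant by $\int|Dg|^m$ thus transfers to all the energies \eqref{eq:energies}, with the same exponent.

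We apply this to the Hopf invariant, so let $m=4n-1$ and $N=\Sp^{2n}$. Take $g$ smooth and constant outside a ball, and let $\Omega$ be the pullback by $g$ of the volume form of total mass one. Whitehead's formula \cite{Wh} states that $H(g)=\int A\wedge\Omega$ for any primitive $A$ of $\Omega$. The coclosed primitive has $|\hat A(\xi)|\le C|\hat\Omega(\xi)|/|\xi|$. The Plancherel theorem, the embedding $L^{2m/(m+1)}\subset\dot H^{-1/2}$ and the bound $|\Omega|\le C|Dg|^{(m+1)/2}$ then give Rivi\`ere's inequality
$$
|H(g)|\le C\int_{\R^m}\frac{|\hat\Omega(\xi)|^2}{|\xi|}\,\rd\xi\le C\|\Omega\|^2_{L^{2m/(m+1)}}\le C\left(\int_{\R^m}|Dg|^m\right)^{\frac{m+1}m}.
$$
Hence $|H(f)|\le C\cE(f)^{(m+1)/m}$ by lemma \ref{lem:standard}(b). Theorem \ref{thm:main} and \eqref{eq:jung} now settle the problem from the introduction.

\begin{theorem}\label{thm:hopf}
Let $n\ge1$, $m=4n-1$ and $0<\delta_0<\sqrt{2+2/(2n+1)}$. Every continuous map $f:\Sp^{m}\to\Sp^{2n}$ satisfies
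$$
|H(f)|\le C(n,\delta_0)\,G_\delta(f)^{\frac{m+1}m}\quad(0<\delta\le\delta_0),\qquad
|H(f)|\le C(n,s)\big((1-s)E_s(f)\big)^{\frac{m+1}m}\quad(0<s<1),
$$
where $C(n,s)$ stays bounded as $s\to1$.
\end{theorem}
\noindent The exponent is optimal by the usual example. For each integer $L\ge1$ there is a $CL$-Lipschitz self-map of $\Sp^{2n}$ of degree $L^{2n}$. Composing it with a fixed smooth map of non-zero Hopf invariant multiplies that invariant by $L^{m+1}$. By lemma \ref{lem:standard}(a) and \eqref{eq:layer}, the energies of the composition are $O(L^m)$.

For $m=3$ we also control crossings without signs, as \cite{vBB} does for curves. For disjoint links let
$$
\bar c(\gamma_1,\gamma_2):=\frac1{4\pi}\iint\frac{|\det(\dot\gamma_1,\dot\gamma_2,\gamma_1-\gamma_2)|}{|\gamma_1-\gamma_2|^3}
$$
denote the average number of crossings of one over the other. Let $J\le|Dg|^2$ be the Jacobian of $g:\R^3\to\Sp^2$. As in \cite{FH}, the co-area formula and the Hardy--Littlewood--Sobolev inequality give
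$$
\iint_{\Sp^2\times\Sp^2}\bar c\big(g^{-1}(y_1),g^{-1}(y_2)\big)\,\rd y_1\rd y_2\le\iint\frac{J(x)J(x')}{4\pi|x-x'|^2}\,\rd x\rd x'\le C\left(\int|Dg|^3\right)^{\frac43}.
$$
Thus every $f$ is homotopic to a smooth map whose fibers cross one another at most $CG_\delta(f)^{4/3}$ times on average.

\section{Singular Extensions}

We now turn from homotopy classes to the maps themselves. Write $E:=E_{m/(m+1)}$ and
$$
\|F\|_{L^{m+1,\infty}}^{m+1}:=\sup_{\lambda>0}\ \lambda^{m+1}\,\big|\{|F|>\lambda\}\big|,
$$
where $|\cdot|$ denotes Lebesgue measure in $\HH$. The map $W$ already extends the boundary datum to the complement of the blocks. It remains to fill each block at a polynomial cost.

\subsection{Local Construction}

The heights in a block of weight $w$ may range over a factor exponential in $w$, so coning off its boundary directly is too expensive. We first enlarge the small features of the boundary map as the height increases, and only then take a cone.

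\begin{proposition}\label{prop:fill}
Let $D$ be one of the blocks of proposition \ref{prop:blocks}. There is a map $U$ from $D$ to $N$, locally Lipschitz except at one interior point, such that $U=W$ on $\partial D$ and $\|DU\|_{L^{m+1,\infty}(D)}\le C\,w(D)$.
\end{proposition}
\begin{proof}
Put $B:=B(a,2t)$ and $M:=\int_B\rho^{-m}$, so that $c\le M\le4^mw(D)$. Let $\mu$ be the probability measure $M^{-1}\rho^{-m}\rd y$ on $B$. For $y\in B$ define the smooth convex function
$$
d_y(x):=\big(|x-y|^2+\rho(y)^2\big)^{1/2}.
$$
It satisfies
\begin{equation}\label{eq:d}
|\nabla d_y|\le1,\qquad \frac{\rho(y)^2}{d_y^3}\,\mathrm{Id}\le\nabla^2d_y\le\frac1{d_y}\,\mathrm{Id},\qquad \rho\le\sqrt2\,d_y ,
\end{equation}
the last because $\rho$ is $1$-Lipschitz. Choose a smooth function $\beta$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$, with $-5\le\beta'\le0$. For $0<h\le t$ set
$$
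\psi_h(x):=x+\frac h{10}\int_B\beta\big(d_y(x)/h\big)\,\nabla d_y(x)\,\rd\mu(y).
$$
This map is smooth in $(x,h)$, and $|\partial_h\psi_h|\le1$. Its derivative
$$
D\psi_h=\mathrm{Id}+\frac1{10}\int_B\Big[\beta'(d_y/h)\,\nabla d_y\otimes\nabla d_y+h\,\beta(d_y/h)\,\nabla^2d_y\Big]\,\rd\mu(y)
$$
is symmetric and at least $\frac12\mathrm{Id}$. Thus $\psi_h$ is strongly monotone, and hence a diffeomorphism of $\R^m$. By \eqref{eq:d} it is the identity where $\rho\ge h$. It therefore maps $\Omega_h:=\{\rho<h\}\subset B$ onto itself.

We claim that
\begin{equation}\label{eq:eigen}
\frac{c\,h}{M\rho(x)}\,\mathrm{Id}\le D\psi_h(x)\le\frac{2h}{\rho(x)}\,\mathrm{Id}\qquad\text{whenever }\rho(x)\le h\le t .
\end{equation}
The upper bound follows from \eqref{eq:d}. If $\rho(x)>h/8$, the lower bound follows from $D\psi_h\ge\frac12\mathrm{Id}$ and $M\ge c$. Suppose that $\rho(x)\le h/8$, and consider $y\in B(x,\rho(x)/2)$. Then $\rho(x)/2\le\rho(y)\le3\rho(x)/2<t$, so $y\in B$. Moreover $d_y(x)\le2\rho(x)\le h/4$. For these $y$ we have $\beta(d_y(x)/h)=1$ and $\nabla^2d_y(x)\ge\mathrm{Id}/(32\rho(x))$, and they form a set of $\mu$-measure at least $c/M$. This proves \eqref{eq:eigen}.

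Let $g(x):=W(x,\rho(x))$ on $\overline B$, so that $|Dg|\le C/\rho$. On the part of $D$ where $h\le t$ define
$$
U(\psi_h(x),h):=g(x)\qquad(x\in\overline B,\ \rho(x)\le h\le t).
$$
This map is Lipschitz, and it agrees with $W$ on the graph of $\rho$. Let $\lambda_-$ and $\lambda_+$ denote the least and greatest eigenvalues of $D\psi_h(x)$. Since $|\partial_h\psi_h|\le1$, the full derivative of $U$ obeys
$$
|DU(\psi_h(x),h)|\le\frac C{\rho(x)\lambda_-}\le\frac{CM}h .
$$
A change of variables, with $\det D\psi_h\le\lambda_-\lambda_+^{m-1}$, gives
$$
\int_{\Omega_h}|DU(x',h)|\,\rd x'\le C\int_{\Omega_h}\frac{\lambda_+^{m-1}}{\rho}\,\rd x\le CMh^{m-1}.
$$
The first estimate shows that $|DU|>\lambda$ forces $h<CM/\lambda$. The second and Chebyshev's inequality then yield
$$
\big|\{(x,h)\in D:h\le t,\ |DU|>\lambda\}\big|\le\int_0^{CM/\lambda}\frac{CMh^{m-1}}\lambda\,\rd h\le C\left(\frac M\lambda\right)^{m+1}.
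$$

What remains of $D$ is the cylinder $\overline B\times[t,2t]$. We have defined $U$ on its base, and we put $U=W$ on its side and lid. This boundary map has Lipschitz constant at most $CM/t$. Extend it to be constant along rays from the center $P$ of the cylinder. Then $|DU(X)|\le CM/|X-P|$ there, which gives the same weak-type bound.
\end{proof}

\subsection{Global Extension}

Let $u:\R^m\to N$ be measurable with $E(u)<\infty$. Chebyshev's inequality gives $G_{\delta_0}(u)\le E(u)/\delta_0$, so proposition \ref{prop:blocks} applies to $u$. Define $U:=W$ outside the blocks, and use proposition \ref{prop:fill} inside them. By \eqref{eq:osc}, Jensen's inequality and Fubini's theorem,
$$
\int_\HH|DV|^{m+1}\le C\iint|u(y)-u(z)|^{m+1}\int_{|y-z|/2}^\infty\frac{\rd h}{h^{2m+1}}\,\rd y\rd z\le CE(u).
$$
Together with \eqref{eq:W} this gives
$$
\|DU\|_{L^{m+1,\infty}}^{m+1}\le CE(u)+C\sum_iw(D_i)^{m+1}\le CE(u)+CG_{\delta_0}(u)^{m+1}.
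$$
Since each block has weight at least $c$, there are at most $CE(u)$ of them. They are compact in $\HH$, so $U=W$ for small $h$, and $W(\cdot,h)\to u$ almost everywhere as $h\to0$. We have shown:

\begin{theorem}\label{thm:extension}
Let $m\ge2$. Every measurable $u:\R^m\to N$ with $E(u)<\infty$ is the trace of a map $U\in W^{1,1}_{\rm loc}(\overline\HH;N)$ that is locally Lipschitz in $\HH$ outside at most $CE(u)$ points and satisfies
$$
\|DU\|_{L^{m+1,\infty}}^{m+1}\le C\big(E(u)+E(u)^{m+1}\big).
$$
\end{theorem}

\subsection{Optimality}

We finish by showing that the exponent $m+1$ cannot be lowered. An extension of weak norm $M$ splits the boundary datum into spheres of diameter $O(M)$ in the universal cover of $N$. We therefore look for a long, thin sphere that admits no splitting into short ones.

\subsubsection{The Target}

The construction combines the mechanism of Stallings' example \cite{St} with the exponential distortion in a Baumslag--Solitar group. Let
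$$
\Gamma:=\big\langle a,\tau,x,b_1,b_2\ \big|\ \tau a\tau^{-1}=a^2,\ \ [b_i,a]=[b_i,\tau]=1,\ \ b_ixb_i^{-1}=axa^{-1}\ \ (i=1,2)\big\rangle .
$$
This is the semidirect product of $\langle a,\tau\mid\tau a\tau^{-1}=a^2\rangle*\langle x\rangle$ with the free group $F_2$ on $b_1,b_2$. Since $a$ has infinite order, the elements $x_j:=a^jxa^{-j}$, $j\in\Z$, freely generate a subgroup $F_\infty$. They satisfy $b_ix_jb_i^{-1}=x_{j+1}$. In particular the word
$$
\omega_\ell:=b_1^\ell\,x\,b_1^{-\ell}\,b_2^\ell\,x^{-1}\,b_2^{-\ell}\qquad(\ell\ge2)
$$
is trivial in $\Gamma$.

Let $Z$ be the presentation complex and $\tilde Z$ its universal cover. Let $A\subset Z$ be the wedge of the three circles $x,b_1,b_2$, and let $\hat A\subset\tilde Z$ be its preimage. This is a graph with vertex set $\Gamma$. Reading $\omega_\ell$ from the identity gives a $1$-cycle in $\hat A$.

\begin{lemma}\label{lem:cocycle}
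There is a homomorphism $\kappa_\ell:H_1(\hat A)\to\Z$ with $\kappa_\ell(\omega_\ell)=1$ that vanishes on every cycle whose vertices have diameter less than $2\ell$ in the word metric of $\Gamma$.
\end{lemma}
\begin{proof}
The vertices in the component of the identity have unique expressions $uv$ with $u\in F_\infty$ and $v\in F_2$. The $b_i$-edges do not change $u$. The $x$-edges run from $uv$ to $ux_{e(v)}v$, where $e(v)$ is the exponent sum of $v$. Call the edges from $v$ to $x_\ell v$ with $e(v)=\ell$ \emph{marked}. Define $\kappa_\ell$ of a cycle as the sum of its coefficients on those marked edges for which the reduced word $v$ begins with $b_1$. The cycle $\omega_\ell$ crosses the marked edge at $b_1^\ell$ positively and the one at $b_2^\ell$ negatively, so $\kappa_\ell(\omega_\ell)=1$.

The map $uv\mapsto u$ sends this component to the Cayley tree of $F_\infty$, and the marked edges are exactly those sent onto the edge from $1$ to $x_\ell$. Thus the coefficients of any cycle on all marked edges sum to zero. A cycle with $\kappa_\ell\ne0$ therefore contains marked edges at two words $v,v'$ with different first letters. Both have length at least $\ell$, so their distance in $F_2$ is at least $2\ell$. The projection $\Gamma\to F_2$ does not increase distances, and the claim follows.
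\end{proof}

Although $\omega_\ell$ is long, it bounds a thin disc. Start the word at its letter $x$ and read it around the rectangle $R_\ell:=[0,2\ell]\times[0,1]$. The short sides then carry $x$, and the long sides carry $b_1^{-\ell}b_2^\ell$ from left to right.

\begin{lemma}\label{lem:strip}
This boundary loop extends to a map $\Delta:R_\ell\to Z$ with Lipschitz constant at most $C\log\ell$.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

Now form the finite complex $X$ and its cover $\hat X$ given by
$$
X:=(Z\times\{*\})\cup(A\times\Sp^{m-1}),\qquad \hat X:=(\tilde Z\times\{*\})\cup(\hat A\times\Sp^{m-1}).
$$
Excision and the K\"unneth formula identify $H_m(\hat X,\tilde Z\times\{*\})$ with $H_1(\hat A)$. This identification is natural for subcomplexes of $\tilde Z$.

Let $\zeta:[0,1]^{m-1}\to\Sp^{m-1}$ be a Lipschitz map of degree one that collapses the boundary to $*$. The product $\Delta\times\zeta$ sends the $m$-sphere $\partial(R_\ell\times[0,1]^{m-1})$ into $X$. Call this map $\alpha_\ell$. With a suitable orientation, one of its lifts to $\hat X$ represents $\omega_\ell$ in $H_1(\hat A)$. The domain of $\alpha_\ell$ is uniformly bi-Lipschitz to the cylinder $\Sp^{m-1}\times[0,2\ell]$ capped by two flat unit discs. The capped cylinder has volume $O(\ell)$ and is conformal to $\Sp^m$. We may thus regard $\alpha_\ell$ as a Lipschitz map on $\Sp^m$ with
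\begin{equation}\label{eq:alpha}
\int|D\alpha_\ell|^m\le C\ell(\log\ell)^m .
\end{equation}

Embed $X$ piecewise linearly in a Euclidean space, and take a compact smooth neighborhood that retracts onto it. Let $N$ be the double of this neighborhood, smoothly embedded in some $\R^\nu$. There are a Lipschitz map $\iota:X\to N$ and a continuous map $P:N\to X$ with $P\circ\iota=\mathrm{id}$. Lift $P$ to a map from the universal cover $\tilde N$ to $\hat X$. Then $\kappa_\ell$ induces a homomorphism
$$
\bar\kappa_\ell:H_m(\tilde N)\to\Z .
$$
Since $P$ is uniformly continuous, its lift sends sets of diameter $d$ to sets of diameter at most $C(d+1)$. By lemma \ref{lem:cocycle}, for large $\ell$,
\begin{equation}\label{eq:vanish}
\bar\kappa_\ell\text{ vanishes on all cycles of diameter at most }c\,\ell .
\end{equation}

Finally, lemma \ref{lem:standard}, \eqref{eq:layer} and \eqref{eq:alpha} provide a smooth map $u_\ell\simeq\iota\circ\alpha_\ell$ that equals a constant $y_0$ outside a ball and has $E(u_\ell)\le C\ell(\log\ell)^m$. One of its lifts $\tilde u_\ell$ satisfies $\bar\kappa_\ell(\tilde u_\ell)=1$.

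\subsubsection{The Lower Bound}

\begin{theorem}\label{thm:optimal}
For each $m\ge2$, the manifold $N$ and the maps $u_\ell$ above have the following property. For large $\ell$, every $U\in W^{1,1}_{\rm loc}(\overline\HH;N)$ with trace $u_\ell$ satisfies $\|DU\|_{L^{m+1,\infty}}\ge c\,\ell$, while $E(u_\ell)\le C\ell(\log\ell)^m$. Hence the power $E^{m+1}$ in theorem \ref{thm:extension} cannot be replaced by any smaller power.
\end{theorem}
\begin{proof}
Let $M:=\|DU\|_{L^{m+1,\infty}}$. It is positive, and we may assume it is finite. Put $q:=m+\frac12$. Extend $U$ by $U(x,h):=u_\ell(x)$ for $h\le0$, so that $U\in W^{1,q}_{\rm loc}(\R^{m+1};N)$. For every $r>0$, integrating the distribution function gives
\begin{equation}\label{eq:tail}
\int_{\HH\cap\{|DU|>M/r\}}|DU|^q\le CM^qr^{m+1-q}.
\end{equation}

Choose $\epsilon>0$ with $\sup|Du_\ell|\le M/\epsilon$, and let $L$ be a large integer multiple of $\epsilon$. Translate the cubical grids of mesh $\epsilon$ and $L$ by a common vector, uniformly distributed in $[0,L]^{m+1}$. Since $q>m$, almost surely the restriction of $U$ to the $m$-skeleton of the fine grid has a continuous representative. On each face it is of class $W^{1,q}$, with derivative the tangential part of $DU$. This is the standard restriction to generic skeleta; see \cite{HL}.

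For the grid of mesh $r$, the expected integral of a non-negative function over the $m$-skeleton is $(m+1)/r$ times its integral over $\R^{m+1}$. Apply this to \eqref{eq:tail} for $r=\epsilon$ and $r=L$, and use Markov's inequality. The set where $|DU|\le M/r$ contributes at most $CM^qr^{m-q}$ on the boundary of each cube. With probability at least $\frac12$ we therefore have
\begin{equation}\label{eq:grid}
\epsilon^{q-m}\int_{\partial Q}|DU|^q\le CM^q,\qquad L^{q-m}\int_{\partial R\cap\HH}|DU|^q\le CM^q
\end{equation}
for all fine cubes $Q$ and all coarse cubes $R$. If $L$ is large, we can fix such a translation for which some coarse cube $R$ contains the closure of $\{u_\ell\ne y_0\}\times\{0\}$ in its interior.

The fine $m$-skeleton of $R$ is simply connected, so $U$ lifts there to a map $\tilde U$ into $\tilde N$. Choose the lift that agrees with $\tilde u_\ell$ on the bottom face. Let $v:\partial R\to\tilde N$ agree with $\tilde U$ on $\partial R\cap\HH$ and be constant on the rest of $\partial R$. It is continuous, since $\tilde U$ is constant on the side faces where $h\le0$. In $H_m(\tilde N)$ we have
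$$
[v]\pm[\tilde u_\ell]=[\tilde U|_{\partial R}]=\sum_{Q\subset R}[\tilde U|_{\partial Q}].
$$
By \eqref{eq:grid} and Morrey's inequality, the images of $v$ and of each $\tilde U|_{\partial Q}$ have diameter at most $CM$. Since $\bar\kappa_\ell(\tilde u_\ell)=1$, statement \eqref{eq:vanish} forces $CM>c\,\ell$.
\end{proof}

\section{Conclusion}

On homotopy classes, the critical fractional energies and the gap potentials are all equivalent to the conformal energy (theorem \ref{thm:main}). The sharp estimate of the Hopf invariant therefore requires no threshold of smoothness (theorem \ref{thm:hopf}). The same decomposition into blocks gives singular extensions with a polynomial bound, whose exponent is optimal among all closed targets (theorems \ref{thm:extension} and \ref{thm:optimal}). Our extremal target has a large fundamental group. We have not determined the best extension exponent for a given simply connected target, and maps from $\R^3$ to $\Sp^2$ are a natural first case.

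\section{Appendix}

\begin{proof}[Proof of lemma \ref{lem:volume}]
Let $(x,h)\in\cB_\eta$ and $B=B(x,h)$.

We first treat small gaps. Since $N\subset\cK$, inequality \eqref{eq:osc} gives $\mathrm{osc}(x,h)\ge c$. In lemma \ref{lem:nguyen}, the pairs with $|y-z|>K\delta h$ contribute at most $C/K$. Fix a large constant $K$ and a small constant $\delta_1\le\delta_0$. For $\delta\le\delta_1$ we then have
$$
1\le Ch^{1-m}\iint_{\Gamma_\delta\cap(B\times B)\cap\{|y-z|\le K\delta h\}}\frac\delta{|y-z|^{m+1}}\,\rd y\rd z .
$$
Integrate over $\cB_\eta$ against $h^{-m-1}\rd x\rd h$. For fixed $y,z,h$, the centers $x$ that contribute form a set of measure at most $Ch^m$. The hyperbolic volume of $\cB_\eta$ is thus at most
$$
C\iint_{\Gamma_\delta}\frac\delta{|y-z|^{m+1}}\int_{|y-z|/(K\delta)}^\infty\frac{\rd h}{h^m}\,\rd y\rd z\le C\,G_\delta(f),
$$
where we used $m\ge2$.

Now let $\delta_1\le\delta\le\delta_0$. Take independent samples $Y_1,\dots,Y_k$ of $f(x+hz)$, with $z$ distributed according to $\varphi$ and $k$ a fixed integer exceeding $2(\diam N)^2/\eta^2$. By Chebyshev's inequality, their mean lies at distance less than $\eta$ from $V(x,h)$ with probability at least $\frac12$. In that event the mean is not in $\cK$, so two of the samples lie more than $\delta_0$ apart. The union bound shows that $|Y_1-Y_2|>\delta_0$ with probability at least $k^{-2}$. Since $\varphi$ is bounded,
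$$
1\le Ch^{-2m}\,|\Gamma_\delta\cap(B\times B)|.
$$
Integrating as before bounds the hyperbolic volume of $\cB_\eta$ by
\[
C\iint_{\Gamma_\delta}\int_{|y-z|/2}^\infty\frac{\rd h}{h^{2m+1}}\,\rd y\rd z\le C\delta_1^{-m}G_\delta(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:standard}]
(a) Let $F$ be the Hardy--Littlewood maximal function of $|Dg|$. Then $|g(x)-g(y)|\le C|x-y|(F(x)+F(y))$ and $\|F\|_{L^m}\le C\|Dg\|_{L^m}$. If $|g(x)-g(y)|>\delta$, it follows that $|x-y|>c\delta/F(x)$ or $|x-y|>c\delta/F(y)$. By symmetry,
$$
G_\delta(g)\le2\int_{\R^m}\int_{\{|y-x|>c\delta/F(x)\}}\frac{\delta^m}{|x-y|^{2m}}\,\rd y\rd x\le C\int_{\R^m}F^m\le C\int_{\R^m}|Dg|^m .
$$

(b) Take a Lipschitz map in the free homotopy class of $\alpha$ whose energy is close to $\cE(\alpha)$. Precompose it with a uniformly Lipschitz self-map of $\Sp^m$ that collapses the disc of radius $r$ about $\infty$ and is the identity outside the disc of radius $2r$. The energy changes by $O(r^m)$. We obtain a map $g$ equal to a constant $y_1$ outside some ball $B(0,R)$.

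There is a Lipschitz path $\gamma:[0,1]\to N$ from $y_1$ to $y_0$ that transports the based class of $g$ to $\alpha$. For $K>1$ redefine
$$
g(x):=\gamma\left(\frac{\log(|x|/R)}{\log K}\right)\quad(R\le|x|\le KR),\qquad g(x):=y_0\quad(|x|\ge KR).
$$
This adds energy $O((\log K)^{1-m})$, which tends to zero as $K\to\infty$. Mollifying and applying $\Pi$ gives a smooth representative with nearly the same energy. For the last claim, place representatives of $\alpha$ and $\beta$ in disjoint balls, reflecting the second to obtain $-\beta$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem:strip}]
Let $v_0$ be the empty word. For $j\ge1$ put $v_j:=\tau v_{\lfloor j/2\rfloor}\tau^{-1}a^{e}$, where $e\in\{0,1\}$ is the parity of $j$. Then $v_j$ represents $a^j$, and for $j\le\ell$ it has length $O(k)$, where $k:=\log\ell$.

A \emph{move} on a word is the application of one defining relation, or the insertion or deletion of one cancelling pair. For even $j$, the word $v_ja$ differs from $v_{j+1}$ by at most one move. For $j=2i+1$, two moves give
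$$
v_ja=\tau v_i\tau^{-1}a^2\ \longrightarrow\ \tau v_i\tau^{-1}\tau a\tau^{-1}\ \longrightarrow\ \tau(v_ia)\tau^{-1}.
$$
By induction, $O(k)$ moves turn $v_ja$ into $v_{j+1}$ for every $j<\ell$.

For each integer $0\le j\le2\ell$, map the segment $\{j\}\times[0,1]$ at constant speed along the word $v_ixv_i^{-1}$, where $i=\min\{j,2\ell-j\}$. The boundary of each unit square of $R_\ell$ now expresses an identity
$$
b\,(v_ixv_i^{-1})\,b^{-1}=v_{i+1}xv_{i+1}^{-1},\qquad b\in\{b_1,b_2\}.
$$
To prove it, commute $b$ past $v_i$, apply $bxb^{-1}=axa^{-1}$, and turn $v_ia$ into $v_{i+1}$. The boundary word of the square thus reduces to the empty word in $O(k)$ moves, through words of length $O(k)$.

Parametrize each of these words on $[0,1]$ at constant speed. A move alters a bounded number of letters and shifts the others by a bounded number of places. It is therefore realized by a homotopy that is $O(k)$-Lipschitz along the word and $O(1)$-Lipschitz in time. Performing all the moves in unit time gives an $O(k)$-Lipschitz null-homotopy, and hence an $O(k)$-Lipschitz filling of the square. These fillings together define $\Delta$.
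\end{proof}

\end{document}
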